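\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Prop}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Rem}[Theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Erw}{\mathbb{E}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sz}[1]{\langle #1\rangle}
\allowdisplaybreaks

\title{Recurrence, transience and local contraction of random difference
equations: reducible matrices with arbitrary tails}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Markov chain $X_n=M_nX_{n-1}+Q_n$ in $\R^d$ driven by independent,
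identically distributed pairs $(M_n,Q_n)$ with invertible $M_n$. Suppose that no
proper affine subspace is invariant and that the matrices do not act by isometries
on any subquotient of $\R^d$. We prove that the chain is either transient from every
point, with bounded Green function, or recurrent from every point and locally
contractive. In the second case it has an essentially unique invariant Radon
measure, and we identify its attractor set. No moments are required, the matrices
may be reducible, and the signs of the coefficients and their dependence are
arbitrary. The condition on isometries is necessary for a recurrent chain to be
locally contractive. A planar example shows that without it the dichotomy itself
can fail.
\end{abstract}

\section{Introduction}

Fix $d\ge1$ and let $(M,Q),(M_1,Q_1),(M_2,Q_2),\ldots$ be independent, identically
distributed (iid) random elements of ${\rm GL}_d(\R)\times\R^d$ with law $\mu$. The
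random difference equation (RDE)
\begin{equation}\label{chain}
X_0^x:=x,\qquad X_n^x:=M_nX_{n-1}^x+Q_n,\quad n\ge1,
\end{equation}
defines a Markov chain on $\R^d$. With $\Psi_n(x):=M_nx+Q_n$ we have
$X_n^x=\Phi_n(x)$, where
$$ \Phi_n:=\Psi_n\circ\dots\circ\Psi_1\quad\text{has linear part}\quad
\Pi_n:=M_n\cdots M_1. $$

The positive recurrent case is understood without moment assumptions. Goldie and
Maller \cite{GM} characterized it for $d=1$. In any dimension, Bougerol and Picard
\cite{BP} showed that an invariant probability can exist only if $M_1\cdots M_n\to0$
a.s., and is then unique, provided that
\begin{itemize}
\item[(H1)] no proper affine subspace of $\R^d$ is a.s.\ invariant under
$x\mapsto Mx+Q$.
\end{itemize}
Thus positive recurrence forces contraction.

When there is no invariant probability, three questions come before any explicit
test. Is recurrence independent of the starting point? Is it decided by the series
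$\sum_n\Prob(|X_n^x|\le t)$? Is the invariant Radon measure of a recurrent chain
unique? By work of Benda \cite{Benda} and of Peign\'e and Woess \cite{PW}, all three
answers are positive if the chain is \emph{locally contractive}, that is, if
\begin{equation}\label{lc}
\lim_{n\to\infty}\|\Pi_n\|\,\mathbf 1_{\{|X_n^x|\le t\}}=0\quad
\text{a.s., for each $x\in\R^d$ and $t>0$.}
\end{equation}
Alsmeyer, Buraczewski and Iksanov \cite{ABI} start from this property, which is
automatic in their setting of nonnegative scalars with $\Pi_n\to0$. They separate
null recurrence from transience by comparing $t\,\Prob(\log Q>t)$ with $-\Erw\log M$,
and they describe the attractor set with \eqref{lc} as a hypothesis. Zerner
\cite{Zerner} gave a series test for a class of contractive nonnegative matrices.

If $\Pi_n$ does not tend to zero, \eqref{lc} needs a proof. For $d=1$ and
$\Erw\log M=0$ it is due to Babillot, Bougerol and Elie \cite{BBE} and to Brofferio
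\cite{Br} under logarithmic moment conditions, which Alsmeyer and Iksanov \cite{AI}
removed for nonnegative coefficients. Brofferio, Peign\'e and Pham \cite{BPP} treated
uniformly positive matrices. Very recently, Aoun, Brofferio and Peign\'e \cite{ABP2}
proved \eqref{lc} for strongly irreducible and proximal matrices with top Lyapunov
exponent zero, assuming second logarithmic moments of $M$, $M^{-1}$ and $Q$.
Sufficient conditions for recurrence in this critical case are given in \cite{ABP1}.

We show that \emph{recurrence forces local contraction}, unless this is prevented
for an obvious algebraic reason. Besides (H1), the only assumption is
\begin{itemize}
\item[(H2)] there are no linear subspaces $V'\subsetneq V$, a.s.\ invariant under
$M$, such that $M$ acts a.s.\ on $V/V'$ by isometries of one fixed Euclidean norm.
\end{itemize}
This is a null recurrent counterpart of the Bougerol--Picard theorem, and it settles
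the three questions above.

The main difficulty comes from reducible matrices with heavy tails. If $M$ is block
triangular, an off-diagonal block of $\Pi_n$ contains the off-diagonal blocks of all
the $M_k$, and these may be large enough to outweigh any contraction on the diagonal.
The chain might then return through cancellations that occur only for special
starting points. Section~\ref{sec:iso} shows that this really happens in an example
violating (H2).

Section~\ref{sec:back} collects known facts and Section~\ref{sec:res} states the
results. They are proved in Section~\ref{sec:proof}, after preparations in
Sections~\ref{sec:prep} and~\ref{sec:over}. Section~\ref{sec:iso} deals with the
necessity of (H2).

\section{Theoretical background}\label{sec:back}

For an affine map $g$ between finite-dimensional normed spaces write
$g(x)=M_gx+Q_g$, and put
$$ \|g\|:=\|M_g\|+|Q_g|,\qquad \sz g:=1+\|g\|. $$
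Composition is written as a product, and $\sz{gh}\le\sz g\sz h$. Let
$\Phi_{k,n}:=\Psi_n\cdots\Psi_{k+1}$, with linear part $\Pi_{k,n}$, and let $B_t$ be
the closed ball of radius $t$ about $0$ in $\R^d$. Stopping times may use auxiliary
iid random variables, one attached to each time step.

Let $\Gamma$ be the semigroup generated by the support of $\mu$ in the affine group.
For $g\in\Gamma$ there is $k\ge1$ such that $\Phi_k$ falls into each neighborhood of
$g$ with positive probability. We call $g$ \emph{contracting} if $M_g$ has spectral
radius less than one, and then denote its fixed point by $x_g$.

The first lemma is contained in \cite[Section 2]{PW}; see in particular Theorem 2.13
there and its proof.

\begin{Lemma}\label{PW}
Suppose that \eqref{lc} holds and that $\liminf_n|X_n^x|<\infty$ a.s.\ for each $x$.
Then there is a nonzero invariant Radon measure $\nu$, unique up to a factor. Its
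support $L$ is a.s.\ the set of accumulation points of $(X_n^x)$ for all $x$. If
$x\in L$ and $f,h\ge0$ are continuous with compact support and $\nu(h)>0$, then
\begin{equation}\label{ratio}
\lim_{n\to\infty}\frac{\sum_{k\le n}f(X_k^x)}{\sum_{k\le n}h(X_k^x)}
=\frac{\nu(f)}{\nu(h)}\quad\text{a.s.}
\end{equation}
\end{Lemma}

Let $\Sigma$ be the random closed set of accumulation points of $(\Phi_n)$ in the
space of all affine maps of $\R^d$. Since the $\Psi_n$ are invertible,
$\{\Sigma\ne\emptyset\}=\{\liminf_n\|\Phi_n\|<\infty\}$ is a tail event, so its
probability is $0$ or $1$.

\begin{Lemma}\label{acc}
Almost surely $\Gamma\Sigma\subset\Sigma$. In particular, if $\Sigma\ne\emptyset$,
then $\Sigma$ contains the constant map $x_g$ for every contracting $g\in\Gamma$.
\end{Lemma}

\begin{proof}
Let $O,O'$ belong to a countable base of open sets, with $O'\cap\Gamma\ne\emptyset$,
and choose $k$ with $\Prob(\Phi_k\in O')>0$. By the conditional Borel--Cantelli
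lemma, if $\Phi_n\in O$ infinitely often, then a.s.\ $\Phi_n\in O$ and
$\Phi_{n,n+k}\in O'$ hold together infinitely often. This gives the first assertion.
For the second, note that $g^j\pi\to x_g$ for $\pi\in\Sigma$.
\end{proof}

A semigroup of matrices is \emph{strongly irreducible} if it preserves no finite
union of nonzero proper subspaces. A matrix is \emph{proximal} if it has a simple
nonzero eigenvalue whose modulus exceeds that of all other eigenvalues. None of the
following facts involves moments.

\begin{Lemma}\label{mat}
Let $\Delta$ be a strongly irreducible semigroup of invertible linear maps of a
Euclidean space $U$.
\begin{itemize}
\item[(a)] If all elements of $\Delta$ have spectral radius one, then $\Delta$
preserves a Euclidean norm.
\item[(b)] There are $p\ge1$, $C>0$ and a strongly irreducible polynomial
representation $N\mapsto\widehat N$ of $\Delta$ on a Euclidean space $W$ such that
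the closure of $\R\widehat\Delta$ contains a map of rank one and
$C^{-1}\|N\|^p\le\|\widehat N\|\le C\|N\|^p$ for $N\in\Delta$.
\item[(c)] Let $N_n$ be the left products of iid matrices whose support generates
$\Delta$. For every $\eta>0$ there is $c>0$ such that
$$ \Prob\big(|N_nu|\ge c\|N_n\||u|\text{ for all }n\ge0\big)\ge1-\eta
\quad\text{for each }u\in U. $$
\end{itemize}
\end{Lemma}

Part (a) is \cite[Theorem 2]{PV}. Part (b) is \cite[Lemma 4.13]{BQ}, where $W$ is a
subquotient of $\wedge^pU$. For (c), we have $\inf_n|N_nu|/\|N_n\|>0$ a.s.\ for each
$u\ne0$ by \cite[Theorem III.3.1 and Proposition III.3.2]{BL}. This infimum is
$1$-Lipschitz in $u$, so compactness of the unit sphere gives the uniformity.

\section{Results}\label{sec:res}

\begin{Theorem}\label{main1}
Assume {\rm(H1)} and {\rm(H2)}. Then exactly one of the following holds.
\begin{itemize}
\item[\rm(T)] For all $t>0$,
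$\ \sup_{x\in\R^d}\sum_{n\ge0}\Prob(|X_n^x|\le t)<\infty$.
\item[\rm(R)] Almost surely, $\liminf_n\|\Phi_n\|<\infty$ and
\begin{equation}\label{ulc}
\lim_{n\to\infty}\|\Pi_n\|\,\mathbf 1_{\{\Phi_n(B_t)\cap B_t\ne\emptyset\}}=0
\quad\text{for all }t>0.
\end{equation}
\end{itemize}
In particular, the chain is locally contractive.
\end{Theorem}

Note that \eqref{ulc} is stronger than \eqref{lc}, because it holds simultaneously
for all starting points and uniformly on compact sets.

\begin{Theorem}\label{main2}
Assume {\rm(H1)} and {\rm(H2)}. The following are equivalent.
\begin{itemize}
\item[(a)] $\sum_n\Prob(|X_n^x|\le t)=\infty$ for some $x$ and $t$.
\item[(b)] $\Prob(\liminf_n|X_n^x|<\infty)>0$ for some $x$.
\item[(c)] There is $t$ such that, a.s., $\liminf_n|X_n^x|\le t$ for all $x$.
\item[(d)] Almost surely, a subsequence of $(\Phi_n)$ converges to a constant map.
\end{itemize}
If they hold, there is a nonzero invariant Radon measure $\nu$, unique up to a
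factor. Its support is
\begin{equation}\label{attr}
L=\overline{\{x_g:\ g\in\Gamma\text{ contracting}\}}.
\end{equation}
Almost surely, $L$ is the set of accumulation points of $(X_n^x)$ for all
$x\in\R^d$. For $f,h$ as in Lemma~\ref{PW}, the limit \eqref{ratio} holds a.s.\ for
all $x\in\R^d$ simultaneously.
\end{Theorem}

The last theorem shows that (H2) is the right hypothesis.

\begin{Theorem}\label{main3}
{\rm(a)} Assume {\rm(H1)} and $\Prob(\liminf_n|X_n^x|<\infty)>0$ for some $x$. Then
the chain is locally contractive if and only if {\rm(H2)} holds.

{\rm(b)} There is an RDE in $\R^2$ satisfying {\rm(H1)}, with $M$ and $Q$
independent, such that $\liminf_n|X_n^x|<\infty$ a.s.\ for $x\in\Z\times\R$ and
$|X_n^x|\to\infty$ a.s.\ for every other $x$.
\end{Theorem}

\begin{Rem}
For $d=1$ our hypotheses say that $M\ne0$ a.s., $\Prob(|M|=1)<1$ and
$\Prob(Mr+Q=r)<1$ for all $r\in\R$. Under these conditions the local contractivity
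assumed in \cite[Section 7]{ABI} is therefore automatic. In any dimension,
Theorem~\ref{main1} gives (T) whenever $\liminf_n\|\Pi_n\|>0$ a.s., whatever the
tail of $Q$. This applies if the top Lyapunov exponent is positive, or if $M$ has
determinant of modulus at least one on some subquotient.
\end{Rem}

\begin{Rem}
Under their assumptions, Aoun et al.\ \cite{ABP2} also prove local contraction of
every one-dimensional projection of the chain, which is not claimed here. We do not
treat singular matrices. Nor do we evaluate the series in Theorem~\ref{main2}(a);
that requires information on the tails, as in \cite{ABI,AI,Zerner}.
\end{Rem}

\begin{Rem}
The proof bounds the probability $\beta$ that a randomly chosen small part of a set
returns to $B_t$ at a time when the image of the whole set is very large. We show
that, with high probability, this does not happen before the image of the whole set
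has become small compared with its position. The next few steps then make the image
a randomly chosen small part of a larger set, so that a return requires two
coincidences. This yields $\beta\le14\eta+\beta^2$ with $\eta$ small, an inequality
of the kind used in renormalization arguments in percolation. The anchors of
Section~\ref{sec:over} are modeled on the regeneration times of Sznitman and Zerner
\cite{SZ} and the pivotal times of Gou\"ezel \cite{Go}.
\end{Rem}

\section{Reductions and algebraic lemmata}\label{sec:prep}

Let $\cA$ be the affine hull of $\Gamma$ in the vector space of affine maps of
$\R^d$. It is closed under composition, because $ab$ is affine in each of $a$ and $b$.

\begin{Lemma}\label{const}
Under {\rm(H2)}, $\cA$ contains a constant map. Under {\rm(H1)} and {\rm(H2)}, it
contains all constant maps and is therefore a linear space.
\end{Lemma}

\begin{proof}
Suppose that $0$ is not in the affine hull of $\{M_g:g\in\Gamma\}$. Then the algebra
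$\mathcal M$ spanned by these matrices carries a linear functional $\chi$ with
$\chi(M_g)=1$ for all $g\in\Gamma$, and $\chi$ is multiplicative. The annihilators of
the composition factors of $\R^d$ are ideals whose product, in a suitable order, is
zero. Hence $\chi$ vanishes on one of them, say $I$. The algebra $\mathcal M/I$ has
a faithful simple module and is thus simple, so $\chi$ identifies it with $\R$. Every
$M_g$ then acts as the identity on the corresponding factor, contrary to (H2).

The values of the constant maps in $\cA$ form a $\Gamma$-invariant affine subspace,
which is $\R^d$ under (H1).
\end{proof}

From now on until the end of Section~\ref{sec:proof} we assume (H1) and (H2). The
Zariski closure $\GG$ of $\Gamma$ in the affine group is a group. Its identity
component $\GG^0$ is an irreducible variety and a normal subgroup of finite index
(see \cite[Chapter 6]{BQ}). Conditions (H1) and (H2) depend only on $\GG$. We call the
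RDE \emph{connected} if $\GG=\GG^0$.

\begin{Lemma}\label{conn}
It suffices to prove Theorem~\ref{main1} for connected RDE.
\end{Lemma}

\begin{proof}
Observed at the successive times at which $\Phi_n\in\GG^0$, the chain is again an
RDE. Its semigroup contains $\Gamma\cap\GG^0$ and so has Zariski closure $\GG^0$.

By Clifford's theorem, a composition factor for $\GG$ is a direct sum of
$\GG$-translates of an irreducible $\GG^0$-module. If $\GG^0$ had bounded image on one
of them, $\GG$ would have bounded image on the factor and would preserve a Euclidean
norm there. So $\GG^0$ satisfies (H2). By Lemma~\ref{const}, the affine hull of
$\GG^0$ contains constant maps. Their values form an affine subspace that lies in
every $\GG^0$-invariant affine subspace. It is $\GG$-invariant because $\GG^0$ is
normal, so it equals $\R^d$. Hence $\GG^0$ satisfies (H1).

There are $k,K,c>0$ such that, given the past up to any time $n$, with probability at
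least $c$ some $n'\in[n,n+k]$ satisfies $\Phi_{n'}\in\GG^0$ and
$\sz{\Phi_{n,n'}^{\pm1}}\le K$. Thus the expected number of visits to $B_t$ is at most
$(k+1)/c$ times that of the observed chain to $B_{K(1+t)}$, and (T) carries over. By
the conditional Borel--Cantelli lemma, a failure of \eqref{ulc} entails its failure
for the observed chain. So (R) carries over as well.
\end{proof}

Assume henceforth that the RDE is connected. A random vector $\theta$ in a
finite-dimensional normed space $E$ is \emph{$\delta$-diffuse} if it falls into each
affine hyperplane with probability at most $\delta$.

\begin{Lemma}\label{diff}
Let $\delta\in(0,1)$.
\begin{itemize}
\item[(a)] If $\theta$ is $\delta$-diffuse, there is $c>0$ such that
$\Prob(|f(\theta)|<c\|f\|)\le2\delta$ for all affine $f:E\to\R^{d+1}$.
\item[(b)] There is an a.s.\ finite stopping time $\sigma\ge1$ such that
$\Theta:=\Phi_\sigma$ is $\delta$-diffuse in $\cA$.
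\end{itemize}
\end{Lemma}

\begin{proof}
(a) Otherwise a limit $f$ of counterexamples of norm one would satisfy
$\Prob(f(\theta)=0)\ge2\delta$.

(b) Let $e=\dim\cA$. Since $\GG$ is irreducible, finitely many proper affine subspaces
of $\cA$ cannot cover $\Gamma$. We can therefore choose $m\ge e/\delta$ points of
$\Gamma$ in general position, and neighborhoods $O_1,\dots,O_m$ of them, such that no
hyperplane meets more than $e$ of the $O_i$. Take $k_i\ge1$ with
$q_i:=\Prob(\Phi_{k_i}\in O_i)>0$.

In one trial, pick $i$ uniformly and make $k_i$ steps. If their product lies in $O_i$,
accept it with probability $\min_jq_j/q_i$. Repeat until a trial is accepted, at time
$\sigma$. Then $\Phi_\sigma=gh$, where $h$ is the product of the rejected trials and
$g$ is independent of $h$ and lies in $O_i$ for a uniformly distributed $i$. So $g$ is
$\delta$-diffuse, and $a\mapsto ah$ is a linear automorphism of $\cA$.
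\end{proof}

We prove Theorem~\ref{main1} by induction on $d$, together with a uniform estimate.
Let $\theta$ be a random vector in $E$, independent of everything else, and let
$A:E\to\R^d$ be affine. Given $t,H>0$, call a time $n\ge0$ a \emph{hit} for
$(A,\theta,\eps)$ if
\begin{equation}\label{hit}
\|\Pi_nM_A\|\ge H\quad\text{and}\quad|\Phi_nA(\theta')|\le t
\ \text{ for some $\theta'$ with }|\theta'-\theta|\le\eps.
\end{equation}
The estimate is the following property.
\begin{itemize}
\item[(P)] For every $\eta>0$ there is $\delta>0$ such that, for every $E$, every
$\delta$-diffuse $\theta$ in $E$ and every $t>0$, there are $\eps,H>0$ with
$$ \sup_A\Prob\big(\text{there is a hit for }(A,\theta,\eps)\big)\le\eta. $$
\end{itemize}

\begin{Prop}\label{ind}
A connected RDE with {\rm(H1)} and {\rm(H2)} satisfies either {\rm(T)}, or both
{\rm(R)} and {\rm(P)}.
\end{Prop}

In dimension $0$, (R) and (P) hold trivially. For the inductive step, fix a minimal
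nonzero subspace $U$ that is invariant under the $M_g$, $g\in\Gamma$. Let $\bar x$
be the orthogonal projection of $x$ onto $U^\perp\cong\R^d/U$, let $\bar g$ be the map
induced by $g$ on $U^\perp$, and put
$$ \bar B_t:=B_t\cap U^\perp,\qquad N_g:=M_g|_U,\qquad N_n:=\Pi_n|_U,\qquad
N_{k,n}:=\Pi_{k,n}|_U. $$
Thus $g(x)=g(\bar x)+N_g(x-\bar x)$. By connectedness the action on $U$ is strongly
irreducible. We write $\hat g$ for the image of $N_g$ under the representation of
Lemma~\ref{mat}(b).

The quotient RDE $(\bar\Phi_n)$ is connected and satisfies (H1) and (H2). If it
satisfies (T), so does the original one. \emph{Until Proposition~\ref{ind} is proved,
we therefore assume that the quotient satisfies {\rm(R)} and {\rm(P)}.} In
particular, for all $t,\eta>0$ there is $b$ such that
\begin{equation}\label{base}
\Prob\big(\|\bar\Phi_n\|\le b\text{ for all $n$ with }
\bar\Phi_n(\bar B_t)\cap\bar B_t\ne\emptyset\big)\ge1-\eta.
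\end{equation}

\begin{Lemma}\label{move}
For each $t$ there is $C$ such that, for all $z,v\in\R^d$ with $|\bar z|\le t$, some
$a\in\cA$ satisfies
$$ a(z)=v\quad\text{and}\quad\|a\|\le C\Big(|\bar v|+\frac{|v|}{1+|z|}\Big). $$
\end{Lemma}

\begin{proof}
If $|z|\le2t+1$, take the constant $v$. Otherwise $|z-\bar z|\ge(1+|z|)/2$. By
Lemma~\ref{const}, $\cA$ contains the span of the linear maps $M_g$. Minimality of $U$
and compactness of its unit sphere give a linear $a_1\in\cA$ with
$a_1(z-\bar z)=v-\bar v$ and $\|a_1\|\le C|v|/|z-\bar z|$. Add the constant
$\bar v-a_1(\bar z)$ to it.
\end{proof}

By irreducibility and compactness there are a finite set $F\subset\Gamma$ and $c>0$
with
\begin{equation}\label{F}
\max_{f\in F}\|NN_fN'\|\ge c\|N\|\|N'\|\quad
\text{for all linear maps $N,N'$ of $U$.}
\end{equation}

\begin{Lemma}\label{w}
There is $w\in\Gamma$ such that $\bar w$ is contracting, $\hat w$ is proximal, and the
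spectral radius of $N_w$ differs from one.
\end{Lemma}

\begin{proof}
We first find $g_j\in\Gamma$ with $M_{\bar g_j}\to0$ and
$|\log\|N_{g_j}\||\to\infty$. By (R) for the quotient there are $a_j\in\Gamma$ with
$M_{\bar a_j}\to0$. If $\log\|N_{a_j}\|$ is unbounded, take a subsequence. Otherwise
use (H2) and Lemma~\ref{mat}(a) to choose $v\in\Gamma$ such that the spectral radius
of $N_v$ is not one. Then take $g_j=v^jf_ja_{n_j}$, with $n_j$ growing fast enough
and $f_j\in F$ given by \eqref{F}.

We may assume that $\hat g_j/\|\hat g_j\|\to\pi\ne0$. Let $\pi_1$ be a map of rank one
in the closure of $\R\hat\Gamma$. By irreducibility there are $h_1,h_2\in\Gamma$ such
that $\hat h_1\pi_1\hat h_2\pi$ has nonzero trace, and this map is then proximal.
Proximality is an open condition, so $\hat h\pi$ is proximal for some $h\in\Gamma$.
For large $j$, $\hat h\hat g_j$ is proximal as well, with spectral radius of order
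$\|\hat g_j\|$. Hence $w=hg_j$ works for large $j$.
\end{proof}

We fix such a $w$.

\begin{Lemma}\label{contr}
If $\liminf_n\|\Phi_n\|<\infty$ a.s., then $\Gamma$ contains a contracting map.
\end{Lemma}

\begin{proof}
Suppose not. Then $N_w$ has spectral radius greater than one. Moreover
$$ c(b):=\inf\{\|N_g\|:g\in\Gamma,\ \|\bar g\|\le b\}>0\quad\text{for every }b, $$
since otherwise $w^jg$ would be contracting for a fixed large $j$ and a suitable $g$.

Choose $t$ such that the event $\{\|\Phi_n\|\le t\text{ infinitely often}\}$ has
positive probability, say $3\eta$. On this event $\Sigma$ contains a map $\pi$ with
$\|\pi\|\le t$ and $N_\pi\ne0$, and hence all $w^jf\pi$ with $f\in F$. By \eqref{F}
there is thus $t'\ge t$ such that, on this event,
$$ \tau:=\inf\{n:\|\bar\Phi_n\|\le t',\ \|N_n\|\ge K\} $$
is finite for every $K$. Apply \eqref{base}, with $t'$, and Lemma~\ref{mat}(c) to the
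steps after $\tau$. Outside an event of probability $2\eta$, each $n>\tau$ with
$\|\Phi_n\|\le t$ satisfies $\|\bar\Phi_{\tau,n}\|\le b$ and
$$ t\ge\|N_n\|\ge c\|N_{\tau,n}\|K\ge c\,c(b)K, $$
where $b$ and $c$ do not depend on $K$. For large $K$ no such $n$ exists. So
$3\eta\le2\eta$, a contradiction.
\end{proof}

\section{An overshoot lemma}\label{sec:over}

Put $\xi(g):=\sz g/\|N_g\|$ and $\xi_n:=\xi(\Phi_n)$. While $\xi_n$ is much smaller
than $r$, the map $\Phi_n$ acts on typical vectors of length $r$ in $U$ essentially
as $N_n$ does. The next lemma concerns times at which the quotient is bounded and
$\Phi_n$ is large. It says that at such times $\xi_n$ is unlikely to be of order $r$
before it has exceeded $r$.

\begin{Lemma}\label{over}
Let $t\ge|x_{\bar w}|+1$ and $0<\eta<1/2$. There is $b>0$ with the following
property. Put
$$ T:=\inf\{n\ge0:\|\bar\Phi_n\|\le b,\ \xi_n\ge r\}. $$
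For every $\alpha\in(0,1)$ and all sufficiently large $r$ and $D$,
\begin{equation}\label{overeq}
\Prob\big(\exists\,n<T:\ \bar\Phi_n(\bar B_t)\cap\bar B_t\ne\emptyset,\
\xi_n\ge\alpha r,\ \sz{\Phi_n}\ge D\big)\le3\eta.
\end{equation}
\end{Lemma}

\begin{proof}
Write $\bar B=\bar B_t$. No constant below depends on $r$.

\medskip\noindent\emph{Step 1. Good maps and links.}
Measure the distance between lines in $W$ by the sine of their angle. Let $u_w$ be a
dominant unit eigenvector of $\hat w$, let $W^-$ be the complementary invariant
hyperplane, and let $\cC_s$ be the closed ball of radius $s$ about the line $\R u_w$.
By irreducibility and compactness there are $\lambda\in(0,1)$ and a finite
$F'\subset\Gamma$ with the following property. Every set of lines of diameter at most
$\lambda$ is sent by some $\hat h$, $h\in F'$, to distance at least $\lambda$ from
$W^-$.

Let $s\le\lambda/4$ be so small that $\cC_{2s}$ avoids $W^-$, and let $t'\ge t+1$. We
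call $g$
\begin{itemize}
\item a \emph{return} if $\bar g\bar B\cap\bar B\ne\emptyset$;
\item \emph{good} if ${\rm diam}\,\hat g\cC_{2s}\le\lambda$ and, in case $g$ is a
return, $\bar g\bar B\subset\bar B_{t'}$;
\item a \emph{link} if $\hat g\cC_{2s}\subset\cC_s$ and $\bar g\bar B\subset\bar B$.
\end{itemize}
The identity and all links are good returns. Products of links are links. If $g$ is
good and $h$ is a link, then $gh$ is good.

If $|\hat gu_w|\ge c\|\hat g\|$, then ${\rm diam}\,\hat g\cC_{2s}\le4s/c$. By
Lemma~\ref{mat}(c) and \eqref{base} we can therefore fix $s$ small and $t'$ large so
that
\begin{equation}\label{allgood}
\Prob(\Phi_n\text{ is good for all }n)\ge1-\eta.
\end{equation}
Write $w=\psi_l\cdots\psi_1$ with the $\psi_i$ in the support of $\mu$. The maps
$g=\psi_i\cdots\psi_1w^j$, $0\le i<l$, $j\ge0$, satisfy $|\hat gu_w|\ge c\|\hat g\|$
and $\|\bar g\|\le C$ uniformly. So we may also require that each of them has a
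neighborhood consisting of good maps.

Let $x_*$ be the fixed point of a contracting element of $\Gamma$ if there is one, and
$0$ otherwise. Put $b:=2t'+|x_*|+2$. Then $\|\bar g\|\le b$ for every good return $g$.

Let $g$ be good and let $u$ be a unit vector with $\R u\in\cC_s$. Choose a unit vector
$v$ with $|\hat gv|=\|\hat g\|$ and put $q=|\hat gu|/\|\hat g\|$. If $q<s$, the lines
through $u\pm qv$ lie in $\cC_{2s}$ and have orthogonal images, which is impossible.
Hence $|\hat gu|\ge s\|\hat g\|$. For a link $h$ it follows that
$\|\hat g\hat h\|\ge s^2\|\hat g\|\|\hat h\|$. So there is $c_0\in(0,1]$ with
\begin{equation}\label{mult}
\|N_{gh}\|\ge c_0\|N_g\|\|N_h\|\quad\text{for $g$ good and $h$ a link.}
\end{equation}

Finally, fix a large $j$. For every good return $g$ there is $h\in F'$ such that
$g'g$ is a link for all $g'$ in a fixed neighborhood of $w^jh$. Hence there are $k_1$
and $c_1>0$ with
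\begin{equation}\label{reach}
\Prob(\Phi_kg\text{ is a link for some }1\le k\le k_1)\ge c_1
\quad\text{for every good return }g.
\end{equation}

\medskip\noindent\emph{Step 2. Anchors.}
Attach an independent fair coin to each time $n\ge1$. The pair consisting of $\Psi_n$
and this coin is the $n$th \emph{letter}. A time $j$ is \emph{alive at} $n\ge j$ if
$\Phi_{j,m}$ is good for all $j\le m\le n$.

Time $0$ is an \emph{anchor}. Let $n\ge1$ be such that $0$ is alive at $n$. The
\emph{root} $k(n)$ is the largest anchor less than $n$ that is alive at $n$. The time
$n$ is \emph{marked} if $\Phi_{k(n),n}$ is a return. It is an \emph{anchor} if
$\Phi_{k(n),n}$ is a link and the $n$th coin shows heads. Once $0$ is no longer alive,
there are no further roots, marked times or anchors.

If $j<k$ are anchors and $j$ is alive at $k$, then iterating the root map from $k$
leads to $j$. So $\Phi_{j,k}$ is a link, and $j$ stays alive as long as $k$ does.
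Consequently, as long as an anchor $k$ is alive, the construction after $k$ coincides
with the construction for the letters after $k$.

Let $\cW$ be the set of finite words whose last time is marked and has root $0$, and
let $\cW_0\subset\cW$ consist of those whose last time is an anchor. We have shown
that, for an anchor $k$, a time $n$ is marked with root $k$ exactly if the letters
$k+1,\dots,n$ form a word in $\cW$. Likewise, $k$ is an anchor exactly if the first
$k$ letters form a concatenation of words in $\cW_0$, and this decomposition is
unique. Let $\Lambda$ and $\kappa$ be the restrictions to $\cW$ and $\cW_0$ of the
measure $\sum_{n\ge1}\Prob(\text{the first $n$ letters}\in\cdot)$. We use the same
symbol for a word and for the product of its maps.

There is $C_0$ such that, for every stopping time $S$,
\begin{equation}\label{straddle}
\Erw\,\#\{n\ge S:\ n\text{ marked},\ k(n)<S\}\le C_0.
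\end{equation}
To see this, suppose that $n$ is counted. By \eqref{reach}, with conditional
probability at least $c_1/2$ there is $n'\in(n,n+k_1]$ such that $\Phi_{k(n),n'}$ is a
link and the coin at $n'$ shows heads. If $0$ is alive at $n'$ and $[n,n')$ contains no
anchor, then $k(n')\le k(n)$, so $\Phi_{k(n'),n'}$ is a link and $n'$ is an anchor.
Thus either $0$ dies by time $n'$ or $[n,n']$ contains an anchor. By \eqref{allgood},
the first anchor from $n$ on stays alive forever with probability at least $1/2$.
Hence, with conditional probability at least $c_1/4$, no time after $n+k_1$ is counted.
This proves \eqref{straddle}. Taking $S=1$ shows that $\Lambda$ is finite.

Next, $\kappa$ is a probability measure. If $0$ is alive forever, each $n\ge1$ for
which $\Phi_n$ is a return is marked, because $\bar\Phi_{k(n)}\bar B\subset\bar B$. By
Lemma~\ref{acc} for the quotient, there are infinitely many such $n$. By the argument
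just given, some positive anchor is then a.s.\ alive forever. The first one is the
unique positive anchor that has root $0$ and is alive forever. Conversely, the
existence of such an anchor implies that $0$ is alive forever. So the probability $q$
in \eqref{allgood} satisfies $q=\kappa(\cW_0)\,q$.

Thanks to the coins, $\kappa$ charges every set of positive probability of finite
sequences of maps whose initial products are good and whose total product is a link.
In particular, it charges each neighborhood of $w^j$ for large $j$. We also claim that,
for some $c_2\in(0,1)$,
\begin{equation}\label{nondeg}
\kappa\Big(\Big\{g:\min_{\bar g\bar B}|f|\ge c_2\|f\|\Big\}\Big)\ge c_2
\quad\text{for all affine }f:U^\perp\to\R^{d+1}.
\end{equation}
Indeed, the $h\in\Gamma$ with $\hat hu_w\notin W^-$ are Zariski dense in $\GG$. By
(H1), the corresponding points $\bar h(x_{\bar w})$ affinely span $U^\perp$. Composing
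with a high power of $w$, we obtain $1+\dim U^\perp$ elements $v_i\in\Gamma$ that send
$\R u_w$ into the interior of $\cC_s$ and $x_{\bar w}$ to affinely independent interior
points of $\bar B$. For large $j$, the map $w^j$ sends $\cC_{2s}$ and $\bar B$ into
arbitrarily small neighborhoods of $\R u_w$ and $x_{\bar w}$. Therefore all sequences
close to the one defining $v_iw^j$ have good initial products (recall $t'\ge t+1$),
their total products are links, and they map $\bar B$ close to
$\bar v_i(x_{\bar w})$. Since $\max_i|f(\bar v_i(x_{\bar w}))|\ge c\|f\|$, we obtain
\eqref{nondeg}.

\medskip\noindent\emph{Step 3. Two occupation estimates.}
Fix $n_0\ge1$ and call an anchor $k$ \emph{early} if $k<T\wedge n_0$. Put
$x_k:=\log(r\|N_k\|)$ and
$$ G(y):=\Erw\,\#\{\text{early anchors }k:\ x_k<y\}. $$
Let $G_{f,c}(y)$ be the same expectation restricted to the anchors with
$\min_{\bar\Phi_k\bar B}|f|<c\|f\|$. We claim that for all $m,\eps>0$ there is $C$ with
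\begin{equation}\label{G1}
G(y+m)\le(1+\eps)G(y)+C,
\end{equation}
and that for every $\eps\in(0,1)$ there are $c\in(0,1]$ and $C$ with
\begin{equation}\label{G2}
G_{f,c}(y)\le\eps G(y)+C.
\end{equation}
The constants do not depend on $y$, $f$ or $n_0$.

By Step 2, these expectations can be computed as follows. Concatenate iid words
$g_1,g_2,\dots$ with law $\kappa$, and count only time $0$ and the ends of these words.
Thus
$$ G(y)=\Erw\,\#\{0\le i<\iota:\ x_i^*<y\},\qquad
x_i^*:=\log(r\|N_{g_i\cdots g_1}\|), $$
where $\iota$ is the first index $i$ for which $g_1,\dots,g_i$ have total length at
least $T\wedge n_0$. This is a bounded stopping time for $(g_i)$. Consider the reversed
products $P_i:=\|N_{g_1\cdots g_i}\|$.

Suppose first that $\inf_iP_i=0$ a.s. Let $\ell:=\min\{i:P_i\le e^{-m}\}$ and choose
$l_0$ with $\Prob(\ell\le l_0)\ge1/(1+\eps)$. Let $E_{i,l}$ be the event that $\ell$,
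computed from $g_i,g_{i-1},\dots,g_{i-l+1}$, equals $l$. For fixed $i$ these events are
disjoint. Moreover, $E_{i,l}$ is independent of $g_1,\dots,g_{i-l}$ and implies
$x_i^*\le x_{i-l}^*-m$. Hence
$$ \Prob(\ell\le l_0)\,G(y+m)=\sum_{l\le l_0}\sum_{i\ge l}
\Prob\big(i-l<\iota,\ x_{i-l}^*<y+m,\ E_{i,l}\big)\le G(y)+l_0, $$
which gives \eqref{G1}.

Now suppose that $\inf_iP_i>0$ with positive probability. Then
$\Prob(P_i>2/c_0)>0$ for some $i$. For otherwise $N_w$ has spectral radius less than
one, by Lemma~\ref{w} and Step 2. In that case $\kappa$ charges $\{\|N_g\|<1/2\}$, and
long runs of such words force $\inf_iP_i=0$ a.s. By \eqref{mult}, products of
arbitrarily large norm thus have positive probability. Such a product may be followed
by words all of whose reversed products have norm bounded below. Using \eqref{mult}
again, we find $l_0$ and $c>0$ such that each visit of $(\log P_i)$ to a given interval
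of length $m$ is, with conditional probability at least $c$, followed by no visit
after $l_0$ further steps. The expected number of visits is therefore bounded. As
$x_i^*$ and $\log(rP_i)$ have the same law, $G(y+m)-G(y)\le C$. This proves \eqref{G1}.

For \eqref{G2}, let $f_i:=f\bar g_1\cdots\bar g_i$. By \eqref{nondeg}, with probability
at least $1-(1-c_2)^l$ some $i\le l$ satisfies
$\min_{\bar B}|f_i|\ge c_2\|f_{i-1}\|$. Furthermore,
$\min_{\bar B}|f_l|\ge\min_{\bar B}|f_i|$ and
$\|f_{i-1}\|\ge\|f\|/\sz{(\bar g_1\cdots\bar g_{i-1})^{-1}}$. So there are $l,c,m$,
independent of $f$, such that a product $g$ of $l$ of the words satisfies
$$ \min_{\bar g\bar B}|f|\ge c\|f\|\quad\text{and}\quad\|N_g\|\le e^m $$
with probability at least $1-\eps/2$. Apply this to the $l$ words that follow an index
$i<\iota$ with $x_i^*<y-m$. Together with \eqref{G1} we get
$$ G(y)-G_{f,c}(y)+l\ge(1-\eps/2)\,G(y-m)\ge(1-\eps)G(y)-C, $$
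which is \eqref{G2}.

\medskip\noindent\emph{Step 4. The contribution of one word.}
For a marked time $n$ with root $k$ and $\gamma=\Phi_{k,n}$, put
$$ y_\gamma:=\log\xi(\gamma),\qquad
\zeta_n:=\xi(\gamma)/\|N_k\|=r\,e^{y_\gamma-x_k}. $$
Let $0=m_0<\dots<m_i=n$ be the times obtained by iterating the root map from $n$, and
let $\gamma_l=\Phi_{m_{l-1},m_l}$. For $x\in B_t$ and $l<i$, the projection of
$\Phi_{m_l}(x)$ lies in $\bar B$. Iterating the identity
$g(x)=g(\bar x)+N_g(x-\bar x)$ therefore gives
$$ \sz{\Phi_n}\le C\sum_{l=1}^i\|N_{m_l,n}\|\sz{\gamma_l}. $$
The maps $\Phi_{m_l,n}$ and $\gamma_l$ are good, so \eqref{mult} yields
$\|N_n\|\ge c_0^2\|N_{m_l,n}\|\|N_{\gamma_l}\|\|N_{m_{l-1}}\|$. Hence
\begin{equation}\label{upper}
\xi_n\le C_1\sum_{l=1}^i\zeta_{m_l}.
\end{equation}

For a lower bound, define $f_\gamma:U^\perp\to\R^{d+1}$ by
$f_\gamma(x)=(\gamma(x),1)$, so that $\|f_\gamma\|\ge\sz\gamma/2-\|N_\gamma\|$. Suppose
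that $k<T$ and
\begin{equation}\label{generic}
\min_{\bar\Phi_k\bar B}|f_\gamma|\ge c\|f_\gamma\|,\qquad
x_k<y_\gamma-\log(6/c),
\end{equation}
for some $c\in(0,1]$. Evaluating $\gamma$ at $\Phi_k(0)$ gives
$\sz{\Phi_n}\ge\frac c2\sz\gamma-2\|N_\gamma\|\sz{\Phi_k}$. Since
$\|N_n\|\le\|N_\gamma\|\|N_k\|$, it follows that $\xi_n\ge\frac c2\zeta_n-2\xi_k$. Both
$\bar\Phi_k$ and $\bar\Phi_n$ map $\bar B$ into $\bar B_{t'}$, so their norms are at
most $b$. Thus $\xi_k<r$, hence $\xi_n>r$, and so $T\le n$. We have shown that
\begin{equation}\label{kill}
k<T\text{ and \eqref{generic} imply }T\le n.
\end{equation}

Take $c$ from \eqref{G2} with $\eps=1/2$. By \eqref{kill} and \eqref{straddle},
$$ \int\Big(\tfrac12G\big(y_\gamma-\log(6/c)\big)-C\Big)\,\Lambda({\rm d}\gamma)
\le C_0. $$
As $\Lambda$ is finite, \eqref{G1} now gives a constant $C_2$, independent of $r$ and
$n_0$, with
\begin{equation}\label{intG}
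\int G(y_\gamma)\,\Lambda({\rm d}\gamma)\le C_2.
\end{equation}

\medskip\noindent\emph{Step 5. Conclusion.}
For $R_0>1$ let
$$ Z:=\sum_{n<T\text{ marked}}\min(1,\zeta_n/r)\,
\mathbf 1_{\{x_{k(n)}>\log R_0\}}. $$
We show that $\sup_r\Erw Z\to0$ as $R_0\to\infty$. Fix $\eps\in(0,1)$, take $c$ from
\eqref{G2}, and put $m=\log(6/c)$. We first restrict the sum to $n<n_0$. Fix
$\gamma\in\cW$ and write $y=y_\gamma$. By \eqref{kill}, a root $k$ followed by $\gamma$
can contribute in only three cases.
\begin{itemize}
\item $x_k<y-m$ and the first inequality in \eqref{generic} fails. By \eqref{G2}, the
expected number of such early anchors is at most $\eps G(y)+C$.
\item $y-m\le x_k<y$. By \eqref{G1}, the same bound holds.
\item $x_k\ge y$, with contribution $e^{y-x_k}$. By \eqref{G1} we have
$G(y+2j)\le2^j(G(y)+C)$. So the expected sum of $e^{(y-x_k)/2}$ over these early
anchors is at most
$$ \sum_{j\ge0}e^{-j}\big(\eps G(y+2j)+C\big)\le4\eps G(y)+C'. $$
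\end{itemize}
If $y\le\log R_0$, only the third case occurs, and then
$e^{y-x_k}\le(e^y/R_0)^{1/2}e^{(y-x_k)/2}$. Integrate over $\gamma$, use \eqref{intG},
and let $n_0\to\infty$. This gives
$$ \Erw Z\le6\eps C_2+C(\eps)\int\min\big(1,(\xi(\gamma)/R_0)^{1/2}\big)\,
\Lambda({\rm d}\gamma). $$
The assertion follows by dominated convergence, since $\eps$ is arbitrary.

Fix $R_0$ so that $\Prob(Z\ge\min(1,\alpha/C_1))\le\eta$ for all $r$, and let
$$ T':=\inf\{n\ge0:\|\bar\Phi_n\|\le b,\ r\|N_n\|\le R_0\}. $$
Let $D>2$, and suppose that the event in \eqref{allgood} occurs. A time $n$ as in
\eqref{overeq} is then positive and marked. If $n\le T'$, all anchors $k<n$ have
$x_k>\log R_0$, and \eqref{upper} gives $Z\ge\min(1,\alpha/C_1)$. It therefore remains
to prove that
\begin{equation}\label{rest}
\Prob\big(\exists\,n:\ T'<n<T,\ \sz{\Phi_n}\ge D\big)\le\eta.
\end{equation}
On $\{T'<T\}$ we have $\sz{\Phi_{T'}}<r\|N_{T'}\|\le R_0$. Since the $N_n$ are
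invertible, $T'\to\infty$ a.s.\ as $r\to\infty$. So if $\|\Phi_n\|\to\infty$ a.s., then
\eqref{rest} holds for large $r$.

Otherwise Lemmata~\ref{contr} and~\ref{acc} show that $(\Phi_n)$ a.s.\ accumulates at
the constant $x_*$. On $\{T'<T\}$ there is then a first $n'>T'$ with
$\|\Pi_{T',n'}\|\le1/R_0$ and $|\Phi_{T',n'}(0)|\le|x_*|+1$. It satisfies
$\|\Phi_{n'}\|\le b$ and $\|N_{n'}\|\le1/r$, so $T\le n'$. Consequently
$$ \max_{T'\le n\le T}\sz{\Phi_n}\le R_0\max_{T'\le n\le n'}\sz{\Phi_{T',n}}. $$
The right-hand side is finite, and its conditional law does not depend on $r$. Hence
\eqref{rest} holds for large $D$.
\end{proof}

\section{Proof of Theorems \ref{main1} and \ref{main2}}\label{sec:proof}

An affine map $A:E\to\R^d$ is called \emph{$\varrho$-separated} if for every $v\in E$
there is $a\in\cA$ with
$$ M_Av=a(A(0))\quad\text{and}\quad\|a\|\le\varrho|v|. $$
This expresses that $A$ spreads out little compared with its position, in every
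direction.

Fix $0<\eta\le1/56$ and $t>0$. Choose $\delta\le\eta$ as in (P) for the quotient and
this $\eta$. Let $\sigma$ and $\Theta$ be given by Lemma~\ref{diff}(b), and fix $K$
with
\begin{equation}\label{K}
\Prob\Big(\max_{n\le\sigma}\sz{\Phi_n^{\pm1}}\le K\Big)\ge1-\eta.
\end{equation}

\begin{Lemma}\label{sep}
For every $\delta$-diffuse $\theta$ there is $\eps\in(0,1]$ with the following
property. For every $\varrho>0$, all sufficiently large $H$ and all $A$,
$$ \Prob\big(\text{there is a hit for $(A,\theta,\eps)$ before }S\big)\le12\eta, $$
where $S:=\inf\{n\ge0:\Phi_nA\text{ is $\varrho$-separated}\}$. The lower bound for
$H$ does not depend on $A$.
\end{Lemma}

\begin{proof}
\emph{Reduction.} Write $\bar A$ for $A$ followed by the projection onto $U^\perp$. Let
$\eps_0,H_0$ be given by (P) for the quotient, $\theta$ and $t$. We shall take
$\eps\le\min(\eps_0,1)$. Choose $\ell\ge1$ with $\Prob(|\theta|>\ell-1)\le\eta$.
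Outside an event of probability $2\eta$, every $\theta'$ in \eqref{hit} has
$|\theta'|\le\ell$, and at every hit $n$ the linear part of $\overline{\Phi_nA}$ has
norm less than $H_0$. Every hit then satisfies
$$ \|\overline{\Phi_nA}\|\le h:=t+H_0(1+\ell)\quad\text{and}\quad\|\Phi_nA\|\ge H. $$
The first time with these two properties is a stopping time that does not involve
$\theta$. Restarting there, we may assume that
$$ \|\bar A\|\le h,\qquad R:=\|A\|\ge H\ge2h. $$
We must show that a hit with $|\theta'|\le\ell$ occurs before $S$ with probability at
most $10\eta$.

\medskip\noindent\emph{What a hit requires.} The map $A_U:=A-\bar A$ takes values in
$U$, and $R/2\le\|A_U\|\le R$. By Lemmata~\ref{diff}(a) and~\ref{mat}(c) we can fix
$\eps$, independently of $A$, $H$ and $\varrho$, such that with probability at least
$1-3\eta$,
$$ |N_nA_U(\theta)|\ge2\eps R\|N_n\|\quad\text{for all }n. $$
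Then $|N_nA_U(\theta')|\ge\eps R\|N_n\|$ whenever $|\theta'-\theta|\le\eps$. Since
$\Phi_nA(\theta')=\Phi_n(\bar A(\theta'))+N_nA_U(\theta')$, a hit at $n$ implies
$R\|N_n\|\le C\sz{\Phi_n}$. It also implies $H\le R\|N_n\|+h\|\Pi_n\|$. So every hit
satisfies
\begin{equation}\label{need}
\xi_n\ge R/C_3\quad\text{and}\quad\sz{\Phi_n}\ge H/C_3,
\end{equation}
with $C_3>1$ independent of $A$, $H$ and $\varrho$.

\medskip\noindent\emph{No early hit.} Let $\varrho_1\in(0,1]$ be specified below. By
Lemma~\ref{acc} for the quotient,
$$ \tau:=\inf\{n:\|M_{\bar\Phi_n}\|\le\varrho_1,\ |\bar\Phi_n(0)|\le|x_{\bar w}|+1\} $$
is a.s.\ finite. After $\tau$, run a copy of $\sigma$, ending at time $\tau'$, and write
$\Theta=\Phi_{\tau,\tau'}$. Discarding probability $\eta$, assume that
$\sz\Theta\le K$. Then $\|M_{\bar\Phi_{\tau'}}\|\le K\varrho_1$, and
$\overline{\Phi_{\tau'}A}$ maps $\{|\theta'|\le\ell\}$ into $\bar B_{t_1}$. Here
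$t_1\ge\max(t,|x_{\bar w}|+1)$ can be chosen independently of $\varrho_1$. Let $b$ be
given by Lemma~\ref{over} for $t_1$ and $\eta$.

Discarding probability $\eta$ once more, assume that
$\max_{n\le\tau'}\sz{\Phi_n^{\pm1}}\le K_1$. The constant $K_1$ depends on $\varrho_1$,
but not on $A$ or $H$. If $H>C_3K_1$, then \eqref{need} excludes hits up to time
$\tau'$.

Put $\Phi_n^*:=\Phi_{\tau',\tau'+n}$, and let $T$ be the time of Lemma~\ref{over} for
this sequence and $r:=K_1R/\varrho_1$. By \eqref{need}, a hit at $\tau'+n$ implies
$$ \bar\Phi_n^*(\bar B_{t_1})\cap\bar B_{t_1}\ne\emptyset,\qquad
\xi(\Phi_n^*)\ge\frac{\varrho_1}{C_3K_1^3}\,r,\qquad
\sz{\Phi_n^*}\ge\frac H{C_3K_1}. $$
As $r\ge H$, Lemma~\ref{over} shows that for large $H$ this happens for some $n<T$ with
probability at most $3\eta$.

\medskip\noindent\emph{Separation.} It remains to prove that $S\le\tau'+T$ outside a
further event of probability $2\eta$. Let $T<\infty$, and put
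$$ g:=\Phi_T^*,\qquad x:=\Phi_\tau A(0),\qquad z:=g(\Theta(x))=\Phi_{\tau'+T}A(0). $$
Since $\cA$ contains the constants, the affine map $a\mapsto(g(a(x)),1)$ on $\cA$ has
norm at least $\sz g/2$. It is independent of $\Theta$. By Lemma~\ref{diff}(a),
outside an event of probability $2\eta$ we have
$$ 1+|z|\ge c\sz g, $$
where $c$ depends only on the law of $\Theta$. Also $|\bar z|\le b(1+t_1)$.

For a unit vector $v\in E$, let $v_1=\Pi_{\tau'}M_Av$ and $v_2=M_gv_1$. Then
$|\bar v_1|\le Kh\varrho_1$ and $|v_1|\le K_1R$. Since $\|N_g\|\le\sz g/r$, we obtain
$$ |\bar v_2|\le bKh\varrho_1,\qquad
|v_2|\le\|N_g\||v_1|+\sz g|\bar v_1|\le(1+Kh)\varrho_1\sz g. $$
By Lemma~\ref{move}, $\Phi_{\tau'+T}A$ is $C\varrho_1$-separated, with $C$ independent
of $\varrho_1$, $A$ and $H$. We take $\varrho_1\le\varrho/C$. The probabilities
discarded after the reduction add up to $10\eta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ind} and Theorem \ref{main1}]
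\emph{Property {\rm(P)}.} Let $\theta$ be $\delta$-diffuse. Let $\eps$ and $\eps_*$ be
given by Lemma~\ref{sep} for $\theta$ and for an independent copy $\theta_*$ of
$\Theta$. Choose $\ell\ge1$ such that each of $|\theta|$ and $\|\theta_*\|$ exceeds
$\ell-1$ with probability at most $\eta$, and put $\varrho:=\eps_*/(2K\ell)$. Take
$H>2K^2(1+t)$ so large that Lemma~\ref{sep} applies to both vectors. For $m\ge-1$ let
$$ \beta_m:=\sup_A\Prob\big(\text{there is a hit $n\le m$ for }(A,\theta,\eps)\big), $$
and define $\beta_m^*$ in the same way for $(\theta_*,\eps_*)$. We claim that
\begin{equation}\label{boot}
\beta_m\le14\eta+\beta_{m-1}^*\beta_{m-1},\qquad m\ge0.
\end{equation}

Fix $A$. On $\{S<\infty\}$ put $z:=\Phi_SA(0)$, run a copy of $\sigma$ from time $S$ to
time $S'$, and write $\Theta=\Phi_{S,S'}$. Outside an event of probability $14\eta$,
there is no hit before $S$, we have $|\theta|\le\ell-1$, and the bound in \eqref{K}
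holds for this copy. For $|\theta'|\le\ell$, separation gives
$$ \Phi_SA(\theta')=z+a(z)\quad\text{with }a\in\cA,\ \|a\|\le\varrho\ell\le\tfrac12. $$
A hit at $n\in[S,S']$ would imply $1+|z+a(z)|\le K(1+t)$ and hence
$1+|z|\le2K(1+t)$. But then $\|\Pi_nM_A\|\le K\varrho(1+|z|)<H$. So there is no such
hit.

Define the linear map $A_*:\cA\to\R^d$ by $A_*(a')=a'(z)$. Then
$$ \Phi_{S'}A(\theta')=A_*(\Theta+M_\Theta a),\qquad M_\Theta a\in\cA,\qquad
\|M_\Theta a\|\le\eps_*. $$
In the same way, $\Pi_{S'}M_A$ maps the unit ball of $E$ into the image under $A_*$ of
the unit ball of $\cA$. Thus $\|\Pi_nM_A\|\le\|\Pi_{S',n}A_*\|$. It follows that every
hit for $(A,\theta,\eps)$ after $S'$ is also a hit for $(A_*,\Theta,\eps_*)$ with
respect to the steps after $S'$.

Let $S''\ge S'\ge1$ be the time of the first hit of the latter kind. Given the past up
to $S$, the map $A_*$ is fixed, and $\Theta$ has the law of $\theta_*$ and is
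independent of the steps after $S'$. Hence $\Prob(S''\le m)\le\beta_{m-1}^*$. Moreover,
$S''$ is a stopping time that does not involve $\theta$. Given the past up to $S''$, we
apply the definition of $\beta_{m-1}$ to the map $\Phi_{S''}A$. It shows that a hit for
$(A,\theta,\eps)$ in $[S'',m]$ has conditional probability at most $\beta_{m-1}$. This
proves \eqref{boot}.

The same argument for $\theta_*$ gives $\beta_m^*\le14\eta+(\beta_{m-1}^*)^2$. Since
$\beta_{-1}^*=0$ and $\eta\le1/56$, induction yields $\beta_m^*\le28\eta$ for all $m$.
Then $\beta_m\le42\eta$ by \eqref{boot}. As $\eta$ is arbitrary and $\delta$ does not
depend on $t$, property (P) follows.

\medskip\noindent\emph{A consequence of {\rm(P)}.} For all $t,\eta>0$ there are
$\eps',H'>0$ such that, for each $x\in\R^d$,
\begin{equation}\label{point}
\Prob\big(\exists\,n:\ \|\Pi_n\|>H',\ \Phi_n(x+B_{\eps'})\cap B_t\ne\emptyset\big)
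\le2\eta.
\end{equation}
Indeed, take $\delta$ from (P), then $\Theta=\Phi_\sigma$ and $K$ as in \eqref{K}, and
then $\eps$ and $H\ge1$ from (P) for the law of $\Theta$. Put $\eps'=\eps/K$, $H'=KH$
and $A(a)=a(x)$. Since $\cA$ contains the constants, on the event in \eqref{K} any $n$
as in \eqref{point} exceeds $\sigma$ and is a hit for $(A,\Theta,\eps)$ with respect to
the steps after $\sigma$.

\medskip\noindent\emph{Transience.} Suppose that $\|\Phi_n\|\to\infty$ a.s. If
$x,X_n^x\in B_t$ and $\|\Pi_n\|\le H'$, then $\|\Phi_n\|\le t+H'(1+t)$. So
\eqref{point}, with $\eta=1/8$, gives $k$ such that
$$ \Prob(X_n^x\in B_t\text{ for some }n\ge k)\le\tfrac12\quad\text{for all }x\in B_t. $$
By the strong Markov property, the expected number of visits to $B_t$ is at most $2k$
from any starting point. This is (T).

\medskip\noindent\emph{Recurrence.} Otherwise $\liminf_n\|\Phi_n\|<\infty$ a.s. Let
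$0<q\le\eps'/t$. By Lemmata~\ref{contr} and~\ref{acc}, the time
$\tau:=\inf\{n:\|\Pi_n\|\le q\}$ is a.s.\ finite, and
$\Phi_\tau(B_t)\subset\Phi_\tau(0)+B_{\eps'}$. Applying \eqref{point} after $\tau$ gives
$$ \Prob\Big(\limsup_{n\to\infty}\|\Pi_n\|\,
\mathbf 1_{\{\Phi_n(B_t)\cap B_t\ne\emptyset\}}>H'q\Big)\le2\eta. $$
Letting $q\to0$ and then $\eta\to0$, we obtain (R). This completes the induction, and
Theorem~\ref{main1} follows by Lemma~\ref{conn}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Under (T) all four statements fail. Under (R), the set $\Sigma$ is a.s.\ nonempty and,
by \eqref{ulc}, consists of constant maps. So (d) holds and $\Gamma$ contains a
contracting $g$. Lemma~\ref{acc} gives (c) with $t=|x_g|$, and (b) and (a) follow.
Lemma~\ref{PW} now provides $\nu$ and $L$.

By Lemma~\ref{acc}, $L$ contains the right-hand side of \eqref{attr}. Conversely, if
$X_n^0\to z$ along a subsequence, then $\Pi_n\to0$ along it. So these $\Phi_n$ are
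eventually contracting, and their fixed points tend to $z$. This proves \eqref{attr}.

Finally, fix $x_0\in L$ and a continuous $h_1\ge0$ with compact support that equals $1$
within distance $1$ of the supports of $f$ and $h$. By \eqref{ulc} and uniform
continuity, a.s.
$$ |f(X_n^x)-f(X_n^{x_0})|+|h(X_n^x)-h(X_n^{x_0})|\le o(1)\,h_1(X_n^{x_0})
\quad\text{for all }x. $$
Since $\sum_nh(X_n^{x_0})=\infty$, and \eqref{ratio} holds at $x_0$ for both $f$ and
$h_1$, it holds for $f$ at every $x$.
\end{proof}

\section{On the role of isometric subquotients}\label{sec:iso}

\begin{proof}[Proof of Theorem \ref{main3}]
(a) Sufficiency of (H2) is part of Theorem~\ref{main1}. If (H2) fails, then
$\inf_n\|\Pi_n\|>0$ a.s. Since some ball is visited infinitely often with positive
probability, \eqref{lc} fails.

(b) Let $\eps_n$ be iid uniform signs. Independently of them, let $J_n$ be iid with
$\Prob(J_n=j)=p_j$, $j\ge1$, where $p_j$ is proportional to $2^{-3^j}$. Put
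$$ n_j:=4^{3^{j+1}},\qquad b_0:=2,\qquad b_j:=b_{j-1}^{4n_j}, $$
and define $X_n=(u_n,v_n)$ by
$$ u_n=u_{n-1}+\eps_n,\qquad v_n=b_{J_n}u_{n-1}+b_{J_n}^{-2}v_{n-1}. $$
An invariant affine subspace contains two points that differ by $(2,0)$. No horizontal
line is invariant, so (H1) holds.

Fix the starting point and let $j=j(n):=\max_{k\le n}J_k$, which tends to infinity.
Since $\sum_j\exp(-p_{j+1}n_j)<\infty$, we a.s.\ have $n\le n_j$ for all large $n$. For
large $n$ and all $i\le n$ it follows that $|u_i|\le2n_j$ and $|v_i|\le3n_j^2b_j$. So
the last time $k\le n$ with $J_k=j$ satisfies
\begin{equation}\label{reset}
|v_k-b_ju_{k-1}|\le3n_j^2/b_j\le1.
\end{equation}

If $u_0\notin\Z$, then $|u_{k-1}|$ is bounded away from zero, so $|v_k|\ge cb_j$. All
steps between $k$ and $n$ have $J_i<j$. Hence
$$ |v_n|\ge cb_j\,b_{j-1}^{-2n_j}-2n_j^2b_{j-1}
=c\,b_{j-1}^{2n_j}-2n_j^2b_{j-1}\longrightarrow\infty. $$

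If $u_0\in\Z$, let $m_j:=\lceil p_j^{-5/2}\rceil$. As $p_{j+1}$ is of order $p_j^3$, with
probability tending to one no $J_k$ with $k\le m_j$ exceeds $j$. The simple random walk
$(u_k)$ has of the order of $m_j^{1/2}$ zeros before $m_j$, and
$p_jm_j^{1/2}\to\infty$. So, with probability tending to one, there is $k\le m_j$ with
$u_{k-1}=0$ and $J_k=j=j(k)$. Almost surely this happens for infinitely many $j$. By
\eqref{reset}, we then have $|u_k|=1$ and $|v_k|\le1$ infinitely often.
\end{proof}

\end{document}
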